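# The standard conjectures for hyperkähler varieties with an isotropic divisor class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the standard conjectures for every projective hyperkähler manifold with a nonzero isotropic divisor class, in particular for every one of Picard number at least five. The deformation type is arbitrary. Within a deformation class of such varieties, we also show that rational Hodge isometries are algebraic and force the Chow motives to be isomorphic. The main step is a proof of the Corti–Hanamura motivic decomposition conjecture, and of the relative Lefschetz standard conjecture modulo rational equivalence, for all Lagrangian fibrations.

## 1. Introduction

We work over $\mathbb C$. Cohomology and Chow groups have rational coefficients. A *hyperkähler variety* is a projective irreducible holomorphic symplectic manifold, and $q$ is its Beauville–Bogomolov form. Call it *isotropic* if it has a divisor class $f\neq0$ with $q(f,f)=0$. This holds if it has a Lagrangian fibration. By Meyer's theorem, it also holds whenever the Picard number is at least $5$.

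**Theorem A.** *Every isotropic hyperkähler variety satisfies the Lefschetz standard conjecture, and hence all the standard conjectures.*

**Theorem B.** *Let $X,X'$ be deformation equivalent isotropic hyperkähler varieties, and let $\varphi:H^2(X)\to H^2(X')$ be a Hodge isometry. Then $\varphi$ is induced by an algebraic cycle. Moreover, there is an isomorphism of Chow motives $\mathfrak h(X)\cong\mathfrak h(X')$ which is multiplicative on cohomology and agrees with $\varphi$ on $H^{2,0}$.*

A *Lagrangian fibration* will mean a surjective projective morphism $\pi:X\to B$ with the following properties:

- $X$ is smooth, connected and quasi-projective of dimension $2n$, with an algebraic symplectic form $\sigma$;
- $B$ is normal and quasi-projective;
- all fibres are connected of pure dimension $n$, and the general fibre is Lagrangian.

Fibres may be reducible and non-reduced. The decomposition theorem gives
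$$K:=R\pi_*\mathbb Q[2n]\cong\bigoplus_j P_j[-j],\qquad P_j=\bigoplus_Z P_{j,Z},$$
where $P_{j,Z}$ is a semisimple perverse sheaf with strict support $Z\subset B$.

**Theorem C.** *Let $\pi:X\to B$ be a Lagrangian fibration and $\eta$ a relatively ample class.*

1. *An element of $CH_{2n}(X\times_BX)$ that acts as zero on every $P_j$ is nilpotent.*
2. *The relative Chow motive decomposes as $\mathfrak h(X/B)=\bigoplus M_{j,Z}$, where $M_{j,Z}$ has realization $P_{j,Z}[-j]$ and vanishes over $B\setminus Z$.*
3. *For $j\ge0$, the class $\eta^j$ induces an isomorphism $M_{-j,Z}\cong M_{j,Z}(j)$.*

These results also have consequences for the known deformation types.

**Corollary D.**

1. *An isotropic variety of $K3^{[n]}$-type has the Chow motive of $S^{[n]}$ for some projective K3 surface $S$.*
2. *Let $S$ be a projective K3 surface that is elliptic or has Picard number at least $4$. Every moduli space $M_H(v)$ of stable sheaves on $S$ of dimension $2n\geq4$, with $v$ primitive and $H$ generic, has the Chow motive of $S^{[n]}$.*
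3. *The Hodge conjecture holds for all powers of every isotropic variety of OG6-type.*

### Previous results

*Standard conjectures.* Charles and Markman [CM] proved them for $K3^{[n]}$-type. Generalized Kummer type follows from work of Foster [Fo] and Donovan–Wang–Zhang; see [Kum, Prop. 4.3]. Hartlieb and Shah [HS] treated OG10-type. Each proof starts from explicit members of the deformation class.

For an arbitrary deformation type, Voisin [Vo2] proved the degree $2$ case for Lagrangian fibrations, assuming the SYZ conjecture. Ancona, Cavicchi, Laterveer and Saccà [ACLS] obtained all degrees in Picard number $2$. They assumed SYZ, and that the fibrations on all birational models are Ngô fibrations with irreducible fibres. They announced a sequel on reducible fibres, for which a strategy is indicated in [An]. Theorem A needs no hypothesis on fibres.

*Hodge isometries.* For K3 surfaces, Theorem B is known without the isotropy assumption [Bu, Hu2, FV]. For $K3^{[n]}$-type, Markman [Ma2] proved that Hodge isometries are algebraic, and Maulik, Shen and Yin [MSY3] obtained isomorphisms of *homological* motives. Theorem B concerns Chow motives and arbitrary deformation types.

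*Motivic decomposition.* Corti and Hanamura [CH] conjectured that the decomposition theorem lifts to relative Chow motives. Among abelian fibrations, this was known for abelian schemes [DM], for fibrations with a good Fourier–Mukai theory such as compactified Jacobians of integral locally planar curves [MSY1], and for the $GL_r$ Hitchin system [MSY2].

### Scope and method

We do not prove the standard conjectures for all hyperkähler varieties. Those with anisotropic Néron–Severi group, including all those of Picard number one, are not covered.

Theorems A and B use the hyperkähler SYZ theorem, recently proved by Engel and Mauri and independently by OpenAI, in the form [SYZ, Thm. 1.2]. Theorem C does not use it. Neither does Theorem A for varieties that have a Lagrangian fibration (Remark 8.3).

Sections 3 and 4 construct cycles on every support. The argument of Section 3 is a version of Ngô's freeness argument [Ng]; a support theorem for general Lagrangian fibrations is proved in [Sup]. Section 5 contains the main new idea. Modulo algebraic equivalence, Hamiltonian flows force the self-intersection of a singular fibre, in a transversal slice, to be a sum of abelian varieties. Kimura's nilpotence theorem then applies, although nothing is known about the motive of the fibre. Section 7 uses a second fibration, an idea of Voisin [Vo2] developed in [ACLS].

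## 2. Preliminaries

### 2.1. Relative correspondences

Let $p:Y\to B$ and $p':Y'\to B$ be projective morphisms from smooth quasi-projective varieties. Following [CH], classes in $CH_*(Y\times_BY')$ are composed by refined intersection with the diagonal of the middle variety. A class of dimension $d$ induces a morphism
$$Rp_*\mathbb Q\to Rp'_*\mathbb Q[2(\dim Y'-d)].$$
This respects composition and restriction to open subsets of $B$. Transposition corresponds to Verdier duality. If $B$ is projective, push-forward to $Y\times Y'$ respects composition and the action on cohomology.

A class is *supported over* a closed set $T\subset B$ if it vanishes over $B\setminus T$. Equivalently, it is represented by a cycle lying over $T$. The composite of classes supported over $T$ and $T'$ is supported over $T\cap T'$.

### 2.2. The general point of a subvariety of the base

In Sections 2–6, $\pi$ is a Lagrangian fibration and $\eta$ is an integral relatively ample class. Fibres carry their reduced structure.

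Fix an irreducible closed subset $Z\subset B$ of dimension $k$. Let $W$ be the disjoint union of the canonical resolutions [BM] of the components of $\pi^{-1}(Z)$ that dominate $Z$. It has pure dimension $n+k$. Let $p:W\to B$ be the projection.

Choose an open set $B^\circ\subset B$ such that $Z^\circ=Z\cap B^\circ$ is nonempty and the following hold.

**(a)** $Z^\circ$ is smooth, $W$ is smooth over $Z^\circ$, and the sheaves $R^i\pi_*\mathbb Q$ are locally constant on $Z^\circ$. For $z\in Z^\circ$, the fibre $W_z$ is the disjoint union of resolutions $\tilde C$ of the components $C$ of $X_z$.

**(b)** On $B^\circ$, each $P_{j,Z}$ is a local system on $Z^\circ$ placed in degree $-k$. For $Z'\ne Z$, the stalks of $P_{j,Z'}$ along $Z^\circ$ lie in degrees $<-k$.

**(c)** There is a morphism $y=(y_1,\dots,y_k):B^\circ\to\mathbb A^k$, étale on $Z^\circ$, such that $y\circ\pi$ is smooth.

For (b), remove the supports that do not contain $Z$, and apply the support condition for intersection complexes to the others. For (c), lift a transcendence basis of $\mathbb C(Z)$ and apply generic smoothness to $y\circ\pi$.

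Functions pulled back from $B$ Poisson-commute. By (c), the Hamiltonian vector fields of the $y_i\circ\pi$ are pointwise independent. They commute, and they are complete because $\pi$ is proper. We obtain a holomorphic action of
$$\mathfrak a=\mathbb C^k$$
on $\pi^{-1}(B^\circ)$ which preserves each fibre and has all its orbits of dimension $k$. The action lifts to $W$ over $Z^\circ$, because canonical resolution commutes with local analytic isomorphisms.

Fix $z\in Z^\circ$. Let $V_j$ be the image of
$$\mathcal H^{j-k}({}^p\tau_{\le j}K)_z\longrightarrow \mathcal H^{j-k}(K)_z=H^{2n+j-k}(X_z).$$
These spaces have three properties.

**(V1)** By (b) and the decomposition theorem, $V_j$ is the stalk at $z$ of the local system underlying $P_{j,Z}$. Any morphism $K\to K[a]$ defined on an analytic neighbourhood of $z$ sends $V_j$ to $V_{j+a}$, through the map it induces on perverse cohomology. This follows from functoriality of truncation. A morphism $P_{j,Z}\to P_{j',Z}$ is determined by the map $V_j\to V_{j'}$, and is invertible if that map is.

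**(V2)** We have $V_j=0$ for $|j|>k$. For $j>k$ this holds because $\dim X_z=n$. Relative hard Lefschetz gives the other case.

**(V3)** Let $r$ and $g$ be the relative correspondences given by pull-back and push-forward along $W\to X$. They induce Verdier dual morphisms $K\to Rp_*\mathbb Q[2n]$ and $Rp_*\mathbb Q[2k]\to K$. Since $W$ is smooth over $Z^\circ$, the second one maps $H^{k+j}(W_z)$ into $V_j$. Self-duality of $K$ gives a perfect pairing $V_{-j}\times V_j\to\mathbb Q$, and
$$\langle g(w),v\rangle=\pm\int_{W_z}w\cdot r(v)\qquad\text{for } w\in H^{k-j}(W_z),\ v\in V_j. \tag{1}$$

Finally, put $e=r\circ g\in CH_{2k}(W\times_BW)$. Its restriction $e_z\in CH_k(W_z\times W_z)$ is an ordinary correspondence.

## 3. Detecting the summands with classes of degree one

**Proposition 3.1.** *Let $0\neq v\in V_j$ and $m=k-j$. There are $u_1,\dots,u_m\in H^1(X_z)$ and a component $C$ of $X_z$ with $\int_Cu_1\cdots u_m\,v\ne0$.*

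*Proof.* Choose a connected analytic neighbourhood $U$ of $z$ in $B$ such that $X_U=\pi^{-1}(U)$ satisfies $H^*(X_U)=H^*(X_z)$. Take a smooth fibre $X_t$ with $t\in U$ general. Define
$$\omega(u,u')=\int_{X_t}u\,u'\,\eta^{n-1}\qquad\text{for } u,u'\in H^1(X_z).$$

*Step 1: $\omega$ has rank at least $2k$.* Specializing along a curve shows that $X_t$ is homologous in $X_U$ to a nonzero effective cycle $\sum m_CC$. Each form $\int_{\tilde C}uu'\eta^{n-1}$ polarizes $H^1(\tilde C)$, and the image of $H^1(X_z)$ in $H^1(W_z)$ is a sub-Hodge structure. Fix $C$ with $m_C>0$. By positivity, the rank of $\omega$ is at least the rank of $H^1(X_z)\to H^1(\tilde C)$.

Let $G$ be the Zariski closure of the image of $\mathfrak a$ in $\operatorname{Aut}(X_z)$. It is a connected commutative algebraic group. A closed $G$-orbit $O\subset C$ is an abelian variety of dimension at least $k$.

Pull $\eta$ back along $G\times X_z\to X_z$ and integrate over loops in $G$. This gives a map $H_1(G)\to H^1(X_z)$. Followed by restriction to $O$, it is the surjection $H_1(G)\to H_1(O)$ composed with the isomorphism $H_1(O)\cong H^1(O)$ given by the ample class $\eta|_O$. Hence $H^1(X_z)\to H^1(O)$ is surjective.

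The kernel of $H^1(C)\to H^1(\tilde C)$ has weight zero, so it dies in $H^1(O)$. Thus $H^1(X_z)\to H^1(\tilde C)$ has rank at least $2k$.

*Step 2: circle actions.* Represent an integral class $u\in H^1(X_U)$ by a closed real $1$-form, and $\eta$ by a closed real $(1,1)$-form. On $U_{\rm reg}$ consider the current
$$\xi=\pi_*(\sigma\wedge u\wedge\eta^{n-1}).$$
Push-forward lowers bidegrees by $(n,n)$, so $\xi$ has type $(1,0)$. It is closed, so it is a holomorphic $1$-form. Let $\zeta$ be the vector field $\sigma$-dual to $\pi^*\xi$. It extends to $X_U$, because $\pi^{-1}(U_{\rm sing})$ has codimension at least $2$. Its flow preserves the fibres and is complete.

On a smooth fibre $X_t$, the holomorphic $1$-forms are the contractions $\sigma_w$ of $\sigma$ with lifts of vectors $w\in T_tB$. Since $\sigma|_{X_t}=0$,
$$\sigma_w(\zeta)=\pm\xi(w)=\pm\int_{X_t}\sigma_w\wedge u\wedge\eta^{n-1}.$$
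So a time-one trajectory of $\zeta$ on the torus $X_t$ has, up to sign, the periods of the integral class Poincaré dual to $u\eta^{n-1}$. It is therefore a closed loop in that class, up to sign. By continuity, the time-one flow is the identity on all of $X_U$. We obtain an action $\mu:S^1\times X_U\to X_U$ over $U$.

Write $\mu^*x=1\otimes x+\vartheta\otimes\iota_u(x)$, where $\vartheta$ generates $H^1(S^1,\mathbb Z)$. As $\mu$ is a map over $U$, the operator $\iota_u$ comes from a morphism $K|_U\to K|_U[-1]$. It is an antiderivation of $H^*(X_z)$, and $\iota_u(u')=\pm\omega(u,u')$ for $u'\in H^1(X_z)$. By (V1),
$$\iota_uV_j\subset V_{j-1},\qquad u\cdot V_j\subset V_{j+1}.$$

*Step 3: conclusion.* By Step 1, there are classes $u_1,\dots,u_{2k}$ and rational linear combinations $\iota_1,\dots,\iota_{2k}$ of the operators $\iota_u$ such that $\iota_au_b+u_b\iota_a=\delta_{ab}$. Suppose that $0\ne v\in V_j$ is killed by every $u_b$. These relations give
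$$u_1\cdots u_{2k}\,\iota_{2k}\cdots\iota_1v=v.$$
Then $V_{j-2k}\ne0$, so $j=k$ by (V2).

Thus, if $j<k$, some class of degree one multiplies $v$ to a nonzero element of $V_{j+1}$. After $m$ steps we reach a nonzero element of $V_k\subset H^{2n}(X_z)$. It has nonzero integral over some component. ∎

**Corollary 3.2.** *The subspace $r(V_j)\subset H^{2n+j-k}(W_z)$ is a sub-Hodge structure.*

*Proof.* By Proposition 3.1, $r$ is injective on $V_{-j}$. By (1), $g:H^{k+j}(W_z)\to V_j$ is surjective. Hence $r(V_j)$ is the image of $H^{k+j}(W_z)$ under the algebraic correspondence $e_z$. ∎

## 4. Cycles on each support

Let $\pi':X'\to B$ be a second Lagrangian fibration. Primes denote the objects attached to it. A *twist* is a homeomorphism $\psi:X\to X'$ over $B$ such that $\psi$ and $\psi^{-1}$ are holomorphic on the smooth loci of the reduced fibres. A twist induces isomorphisms $\psi_*:P_{j,Z}\to P'_{j,Z}$. The identity is a twist.

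**Proposition 4.1.** *For every twist $\psi$ and all $j,Z$, there is a class $\phi^\psi_{j,Z}\in CH_{2n+j}(X\times_BX')$, supported over $Z$, that induces an isomorphism $P_{j,Z}\to P'_{-j,Z}$. On $P_{j,Z}$ one has $\phi^\psi_{j,Z}=\pm\psi_*\circ\phi^{\rm id}_{j,Z}$.*

*Proof.* By (V2) we may assume $m=k-j\geq0$. Choose $B^\circ$ as in §2.2 for both fibrations.

Each composite $\tilde C\to X_z\to X'_z$ is continuous and generically holomorphic. By Riemann's extension theorem it is holomorphic. It is thus a birational morphism onto a component $C'$. The bijection $C\mapsto C'$ commutes with monodromy, since it describes $\psi_*$ on $R^{2n}\pi_*\mathbb Q$. So there is an open and closed subset $D\subset W\times_{Z^\circ}W'$ with fibre $D_z=\bigsqcup_C\tilde C\times\tilde C'$.

Let $N$ be the image of $H^1(X_z)$ in $H^1(W_z)$. It is polarized by $b(u,u')=\int_{W_z}uu'\eta^{n-1}$. By birational invariance of $H^1$, the map $\psi_*$ identifies $N$ with $N'$ as a Hodge structure, compatibly with monodromy. The tensor inverse to $b$ is therefore a monodromy-invariant Hodge class
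$$\ell_z\in N\otimes N'\subset H^2(W_z\times W'_z).$$
By the global invariant cycle theorem and semisimplicity, $\ell_z$ comes from a Hodge class on a smooth compactification of $W\times_{Z^\circ}W'$. By the Lefschetz $(1,1)$ theorem, it comes from a divisor class $\ell$.

Extend $\ell^m\cap[D]$ to a class $\Gamma\in CH_{2n+j}(W\times_BW')$, and set
$$\phi^\psi_{j,Z}=g'\circ\Gamma\circ r.$$

For $v\in V_j$, define $s_C(v)\in\bigwedge^mN^\vee$ by
$$s_C(v)(u_1\wedge\dots\wedge u_m)=\int_{\tilde C}u_1\cdots u_m\,r(v).$$
Then $s_{C'}(\psi_*v)=s_C(v)$. Let $b_m$ be the polarization of $\bigwedge^mN^\vee$ induced by $b$. Using (1) and expanding $\ell_z^m$, we find for $v,w\in V_j$ that
$$\langle\phi^\psi_{j,Z}v,\psi_*w\rangle=\pm\int_{D_z}\ell_z^m\cdot\big(r(v)\otimes r'(\psi_*w)\big)=\pm m!\sum_Cb_m\big(s_C(v),s_C(w)\big). \tag{2}$$

The map $(s_C):V_j\to\bigoplus_C\bigwedge^mN^\vee$ is injective by Proposition 3.1. Its image is a sub-Hodge structure by Corollary 3.2. A polarization is nondegenerate on every sub-Hodge structure, so the form (2) is nondegenerate. Since $\dim V_j=\dim V'_{-j}$, the first assertion follows from (V1).

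The right side of (2) does not depend on $\psi$, and $\psi_*$ preserves the duality pairing up to sign. This gives the second assertion. ∎

## 5. Nilpotence

**Lemma 5.1.** *Let $\mathfrak a=\mathbb C^k$ act holomorphically on a projective variety. In its group of cycles modulo algebraic equivalence, the span of the invariant subvarieties is stable under Chern classes of equivariant vector bundles.*

*Proof.* Chern classes are polynomials in Segre classes, which are defined using $\mathcal O(1)$ on a projective bundle. So it suffices to show that $c_1(L)$ is algebraically equivalent to an invariant divisor, for an equivariant line bundle $L$ on an irreducible projective variety $Y$.

Let $G$ be the Zariski closure of the image of $\mathfrak a$ in the automorphism group of the pair $(Y,L)$. It is a connected commutative algebraic group. The kernel of its action on $Y$ lies in $\mathbb G_m$. After an equivariant resolution, we may assume $Y$ smooth.

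By the Nishi–Matsumura theorem (see [Br]), there is an equivariant morphism $a:Y\to G/H$, where $H$ is affine and $G/H$ is an abelian variety. Thus $Y=G\times^HF$, with $F$ smooth and projective. The group $H$ permutes the components of $F$ transitively.

Since $H$ is affine, $F$ has an $H$-linearized ample line bundle $M$. Since $H$ is commutative, for large $m$ it has eigenvectors $s\in H^0(F,L\otimes M^m)$ and $s'\in H^0(F,M^m)$. By transitivity, neither vanishes on a component of $F$. Hence $s/s'$ is a rational section of $L|_F$ that transforms by a character of $H$.

This section extends to a $G$-invariant rational section of $L\otimes a^*L_0$, where $L_0$ is the line bundle on $G/H$ attached to the inverse character. Its divisor is invariant. The bundle $L_0$ is translation invariant, hence algebraically trivial. ∎

**Proposition 5.2.** *The class $e_z$ is algebraically equivalent to a linear combination of $k$-dimensional subvarieties of $W_z\times W_z$ that are abelian varieties.*

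*Proof.* The slice $S=(y\circ\pi)^{-1}(y(z))$ is smooth of dimension $2n-k$. It is $\mathfrak a$-invariant and contains $X_z$.

By definition, $e$ is the refined intersection of $W\times W$ with the diagonal of $X$. Over $B^\circ$, both $W$ and $X$ are smooth over $\mathbb A^k$. By compatibility of Gysin maps, $e_z$ is therefore the refined intersection of $W_z\times W_z$ with the diagonal of $S$. By [Fu, Prop. 6.1],
$$e_z=\big\{c(\mathrm{pr}_1^*T_S)\cap s(W_z\times_SW_z,\ W_z\times W_z)\big\}_k .$$

Let $\mathfrak a$ act diagonally. Then $T_S$ is equivariant and the subscheme $W_z\times_SW_z$ is invariant. Its Segre class is computed from powers of the exceptional divisor on the blow-up, to which the action lifts. By Lemma 5.1, $e_z$ is algebraically equivalent to a combination of invariant irreducible subvarieties $A$ of dimension $k$.

Every orbit has dimension $k$. So the singular locus of $A$ is empty, and $A$ is a single orbit. Thus $A$ is a projective quotient of $\mathbb C^k$ by a lattice. ∎

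We use two nilpotence theorems for self-correspondences of degree zero.

- A homologically trivial one on a disjoint union of abelian varieties is nilpotent (Kimura [Ki, Prop. 7.5]).
- An algebraically trivial one on any smooth projective variety is nilpotent (Voevodsky [Voe], Voisin [Vo1]).

**Proof of Theorem C(1).** Let $\alpha$ act as zero on all $P_j$. Choose a closed set $T$ that is minimal among those over which some positive power of $\alpha$ is supported. Replace $\alpha$ by that power. Suppose that $T\neq\emptyset$.

Let $Z$ be a component of $T$. Choose $B^\circ$ as in §2.2, with $T\cap B^\circ=Z^\circ$. Push-forward by a proper surjection is surjective on rational Chow groups. So over $B^\circ$ we can write
$$\alpha=g\,a\,r,\qquad a\in CH_{2n}(W\times_{Z^\circ}W).$$
It follows that
$$\alpha^{N+1}=g\,(ae)^Na\,r,\qquad e\,a\,e=r\,\alpha\,g. \tag{3}$$

Take $z\in Z^\circ$ very general. By (V3), $g$ maps $H^*(W_z)$ into $\bigoplus V_j$. By (V1), $\alpha$ kills this space. So $e_za_ze_z$ is homologically trivial.

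By Proposition 5.2, $e_z$ is algebraically equivalent to a composite $uv$. Here $v$ is a correspondence from $W_z$ to a disjoint union $A$ of abelian varieties, and $u$ goes back. The self-correspondence $c=va_zu$ of $A$ has degree zero, and in cohomology
$$c^3=v\,a_z\,(e_za_ze_z)\,a_z\,u=0.$$
By Kimura's theorem, $c$ is nilpotent. Hence so is $a_zuv$. Some power of $a_ze_z$ is therefore algebraically trivial. By the Voevodsky–Voisin theorem, $a_ze_z$ is nilpotent.

A cycle that is rationally trivial on a very general fibre is rationally trivial over a dense open set. So, after shrinking $B^\circ$ while keeping $Z^\circ$ nonempty, $ae$ is nilpotent. By (3), some $\alpha^N$ is supported over $B\setminus B^\circ$. Then $\alpha^{N+1}$ is supported over $T\setminus B^\circ$, contradicting minimality. ∎

## 6. The motivic decomposition

The next lemma is a filtered version of an argument of Kleiman [Kl].

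**Lemma 6.1.** *Let $H=\bigoplus H_j$ be the weight decomposition of a finite-dimensional $\mathfrak{sl}_2$-module, with raising operator $L$ and lowering operator $\Lambda$. Put $F_m=\bigoplus_{j\le m}H_j$. Let $R\subset\operatorname{End}(H)$ be a unital subalgebra containing $L$. Suppose that, for each $j>0$, some $\theta_j\in R$ satisfies $\theta_jF_m\subset F_{m-2j}$ for all $m$ and induces a bijection $\operatorname{gr}^F_j\to\operatorname{gr}^F_{-j}$. Then $R$ contains $\Lambda$ and the projectors onto the $H_j$.*

*Proof.* Multiply $\theta_j$ on the left by a polynomial in $\theta_jL^j$. By Cayley–Hamilton, we may assume that it induces the inverse of $L^j$ on $\operatorname{gr}^F_j$.

We argue by induction on the largest weight $m$. The case $m=0$ is trivial. If $m>0$, then $\theta_m$ kills $F_{m-1}$ and maps $H_m$ to $H_{-m}$. So it is exactly the inverse of $L^m$, extended by zero.

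Write the isotypic component of highest weight $m$ as $\operatorname{Sym}^m(\mathbb Q^2)\otimes H_{-m}$. The operators $L^a\theta_mL^b$, for $0\le a,b\le m$, vanish on the other isotypic components. On this one they form a full set of matrix units for $\operatorname{Sym}^m(\mathbb Q^2)$. Thus $R$ contains the projector $\epsilon$ onto this component, and also $\Lambda\epsilon$.

The operators $(1-\epsilon)\theta_j(1-\epsilon)$ satisfy the hypothesis on $(1-\epsilon)H$. By induction, $\Lambda(1-\epsilon)\in R$. Hence $\Lambda\in R$. The weight projectors are polynomials in $[L,\Lambda]$. ∎

**Proof of Theorem C(2) and (3).** Choose one general point on each support $Z$, and write $V_{j,Z}$ for the corresponding space $V_j$. Put $V=\bigoplus_{j,Z}V_{j,Z}$. By (V1), the action of a relative correspondence on $\bigoplus P_j$ is determined by its action on $V$. By relative hard Lefschetz, $V$ is an $\mathfrak{sl}_2$-module with raising operator $\eta$ and weights $j$. Let $R$ be the image of $CH_*(X\times_BX)$ in $\operatorname{End}(V)$. It is a graded subalgebra.

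Write $\phi_{j,Z}=\phi^{\rm id}_{j,Z}$, and consider
$$\theta_j=\sum_Zc_Z\,\phi_{j,Z},\qquad c_Z\in\mathbb Q. \tag{4}$$
For each support $Z$, the determinant of $\theta_j:V_{j,Z}\to V_{-j,Z}$ is a polynomial in the coefficients. It is nonzero by Proposition 4.1. So for general coefficients, $\theta_j$ induces an isomorphism $P_j\to P_{-j}$. By Lemma 6.1, $R$ contains the projectors $p_j$ onto the $P_j$.

We show by induction on $\dim Z$ that $R$ contains the projector $p_{j,Z}$ onto $P_{j,Z}$. The class $\phi_{j,Z}$ is supported over $Z$, so it kills $P_{j,Z'}$ unless $Z'\subset Z$. Therefore
$$\Big(p_j-\sum_{Z'\subsetneq Z}p_{j,Z'}\Big)\phi_{-j,Z}\,\phi_{j,Z}$$
is invertible on $P_{j,Z}$ and zero on all other summands. A polynomial in it equals $p_{j,Z}$.

By part (1), the kernel of $CH_{2n}(X\times_BX)\to R$ is a nil ideal. Hence the $p_{j,Z}$ lift to orthogonal idempotents whose sum is the diagonal. These define the motives $M_{j,Z}$.

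The realization of $M_{j,Z}$ has a single perverse cohomology sheaf, namely $P_{j,Z}$ in degree $j$. Over $B\setminus Z$ its idempotent is nilpotent by part (1), hence zero. This proves (2).

The classes $\eta^j$ and $\theta_j$ give morphisms in both directions between $M_{-j,Z}$ and $M_{j,Z}(j)$. Both composites are invertible on perverse cohomology. By Cayley–Hamilton they are invertible modulo a nil ideal, hence invertible. This proves (3). ∎

**Proposition 6.2.** *Let $\psi:X\to X'$ be a twist. Some $\alpha\in CH_{2n}(X\times_BX')$ induces $\psi_*$ on every $P_j$. Every such $\alpha$ is an isomorphism $\mathfrak h(X/B)\to\mathfrak h(X'/B)$.*

*Proof.* By the preceding proof and Cayley–Hamilton, some relative correspondence $\chi_{j,Z}$ induces the inverse of $\phi_{-j,Z}:P_{-j,Z}\to P_{j,Z}$ and kills all other summands. By Proposition 4.1, we can take
$$\alpha=\sum_{j,Z}\pm\,\phi^\psi_{-j,Z}\circ\chi_{j,Z}.$$
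The same construction for $\psi^{-1}$ gives a class $\alpha'$. For any $\alpha$ inducing $\psi_*$, both $\alpha'\alpha$ and $\alpha\alpha'$ are unipotent by Theorem C(1). ∎

## 7. Proof of Theorem A

Fix the underlying smooth manifold $M$ of a hyperkähler variety of dimension $2n$. Fix a connected component $\mathcal T$ of its Teichmüller space. All members of $\mathcal T$ have cohomology $H^*(M)$. A member is projective exactly when it has a rational $(1,1)$-class of positive square [Hu1]. We use four known results.

**(F1) The Looijenga–Lunts–Verbitsky algebra** [LL, Ve1]. Write $L(a)$ for cup product with $a\in H^2(M)$. There are operators $\Lambda(a)$ of degree $-2$, linear in $a$, such that $2\Lambda(a)/q(a,a)$ is the dual Lefschetz operator of $a$ whenever $q(a,a)\ne0$. Together with the $L(a)$, they generate the orthogonal Lie algebra of the sum of $H^2(M)$ and a hyperbolic plane. Its subalgebra $\mathfrak{so}(H^2(M))$ acts on $H^*(M)$ by derivations.

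In particular, let $f,\eta$ be isotropic with $q(f,\eta)=1$. Then the pairs $(L(\eta),\Lambda(f))$ and $(L(f),\Lambda(\eta))$ generate commuting $\mathfrak{sl}_2$-triples. We call their weights the $\eta$-weight and the $f$-weight. These add up to $d-2n$ on $H^d$. The $\eta$-weights of $f$, $\langle f,\eta\rangle^\perp$ and $\eta$ are $-n$, $1-n$ and $2-n$.

**(F2) Equal periods.** Let $X,X'\in\mathcal T$ be projective with the same period. By the Torelli theorem [Ve2] and [Hu1], an algebraic cycle induces a ring isomorphism $H^*(X)\to H^*(X')$ that is the identity on $H^2$. Its transpose induces the inverse. Its only dominant component is the graph of a birational map; see [Ma1, Thm. 3.2].

By Rieß [Ri], this birational map extends to an isomorphism of Chow motives, given by a limit of graphs of isomorphisms. That isomorphism is multiplicative on cohomology and is the identity on $H^{2,0}$.

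**(F3) Existence of fibrations.** Let $X\in\mathcal T$ be projective and let $f\ne0$ be an isotropic divisor class on $X$. Then some $X_1\in\mathcal T$ with the same period has a Lagrangian fibration for which a nonzero multiple of $f$ is the pull-back of an ample class.

Indeed, normalize $f$ to be primitive and in the closure of the positive cone. On a very general deformation of $(X,f)$, the Picard group is generated by $f$, and $f$ is nef. By [SYZ, Thm. 1.2], a nef isotropic line bundle is semiample. Soldatenkov and Verbitsky [SV2] show that, if $f$ is semiample on one deformation of $(X,f)$, then every period of such a deformation is attained by one on which $f$ is semiample. By Matsushita's theorems, recalled in [SV2, §2.2], the resulting morphism is a Lagrangian fibration in our sense.

**(F4) Degenerate twistor deformations** [SV1], [SV2, §2.3]. Let $\pi:X\to B$ be a Lagrangian fibration with $X\in\mathcal T$, and let $\kappa$ be a Kähler form on $B$. For every $t\in\mathbb C$, the form $\sigma+t\pi^*\kappa$ is the holomorphic symplectic form of a hyperkähler manifold $X_t\in\mathcal T$. The map $\pi$ is holomorphic and Lagrangian on $X_t$, and its fibres keep their complex structures. So, when $X_t$ is projective, the identity of $M$ is a twist $X\to X_t$.

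Now let $\pi:X\to B$ be a Lagrangian fibration of a hyperkähler variety. Let $f$ be the pull-back of an ample class on $B$, and let $h$ be ample on $X$. Let $\eta$ be the isotropic class in $\langle f,h\rangle$ with $q(f,\eta)=1$. It is a positive multiple of $h$ modulo $f$, so it is relatively ample.

Let $H_j\subset H^*(X)$ be the subspace of $\eta$-weight $j$. Let $F_j$ be the image of $H^*(B,{}^p\tau_{\le j}K)$ in $H^*(X)$.

**Proposition 7.1.** *One has $F_j=\bigoplus_{i\le j}H_i$, and the operator $\Lambda(f)$ is algebraic. Moreover, there are classes $\epsilon_j\in CH_{2n}(X\times_BX)$ that act on $H^*(X)$ as the projector onto $H_j$, and on $\bigoplus_iP_i$ as the projector onto $P_j$.*

*Proof.* The first assertion is known (compare [SY]); we recall the argument. Put $G^i=\bigoplus_dF_{d-2n-i}H^d(X)$. Then
$$L(f)G^i\subset G^{i+2},\qquad \operatorname{gr}_G^i=\bigoplus_jH^i(B,P_j).$$
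By [dCM, Thm. 2.1.4], $L(f)^i:\operatorname{gr}_G^{-i}\to\operatorname{gr}_G^i$ is bijective for $i\ge0$. So $G$ is the monodromy filtration of $L(f)$. By uniqueness of that filtration, $G^i$ is the sum of the spaces of $f$-weight at least $i$. The two weights add up to $d-2n$, which gives the first assertion.

Apply Lemma 6.1 to $H^*(X)\oplus V$, with raising operator $\eta$. Take for $R$ the image of $CH_*(X\times_BX)$. The class $\theta_j$ of (4) induces a morphism $K\to K[-2j]$, so it maps $F_m$ into $F_{m-2j}$. It induces an isomorphism $P_j\to P_{-j}$, hence a bijection
$$\operatorname{gr}^F_j=H^*(B,P_j)\longrightarrow H^*(B,P_{-j})=\operatorname{gr}^F_{-j}.$$
By the lemma, $R$ contains the lowering operator and the weight projectors. On $H^*(X)$ the lowering operator is $\Lambda(f)$. Both actions are graded, so the projectors are induced by classes of dimension $2n$. ∎

**Proof of Theorem A.** Let $X\in\mathcal T$ be an isotropic hyperkähler variety, and let $f$ be any nonzero isotropic divisor class on it. Take $X_1$ as in (F3). By Proposition 7.1, $\Lambda(f)$ is algebraic on $X_1$. The operators $\Lambda(a)$ are determined by the ring structure and $q$. So the first isomorphism in (F2) shows that $\Lambda(f)$ is algebraic on $X$.

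Let $h$ be ample on $X$. Then $q(f,h)\neq0$, so the plane $\langle f,h\rangle$ is spanned by $f$ and a second rational isotropic class $f'$. By the previous paragraph, $\Lambda(f')$ is also algebraic. By linearity, so is $\Lambda(h)$.

Thus the dual Lefschetz operator of $h$ is algebraic. This is the Lefschetz standard conjecture, which implies the other standard conjectures over $\mathbb C$ [Kl]. ∎

## 8. Proofs of Theorem B and Corollary D

For an isotropic vector $0\neq f\in H^2(M)$ and $a\in f^\perp$, put
$$\nu_{f,a}(x)=q(x,f)a-q(x,a)f,\qquad E_{f,a}=\exp(\nu_{f,a}).$$
The Eichler transvections $E_{f,a}$ form a subgroup $N_f\subset O(H^2(M))$. It fixes $f$ and changes each vector of $f^\perp$ by a multiple of $f$. It acts transitively on the isotropic vectors $\eta$ with $q(f,\eta)=1$.

**Proposition 8.1.** *In (F4), suppose that $f=[\pi^*\kappa]$ is the pull-back of an ample class, and that $X$ and $X'=X_t$ are projective. Then there is an isomorphism $\mathfrak h(X)\cong\mathfrak h(X')$ that is multiplicative on cohomology and sends $[\sigma]$ to $[\sigma]+tf$.*

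*Proof.* Choose $\eta,\epsilon_j$ on $X$ and $\eta',\epsilon'_j$ on $X'$ as in Proposition 7.1. Let $\alpha$ be given by Proposition 6.2, and put
$$\beta=\sum_j\epsilon'_j\,\alpha\,\epsilon_j .$$
This class induces the identity on each $P_j=P'_j$. By Proposition 6.2, it is an isomorphism of relative Chow motives, hence of absolute ones. On $H^*(M)$ it maps $H_j$ to $H'_j$ and induces the identity on $\operatorname{gr}^F$. These two properties determine its action.

Choose $a\in\langle f,\eta\rangle^\perp$ with $E_{f,a}\eta=\eta'$. By (F1), exponentiating the derivation $\nu_{f,a}$ gives a ring automorphism $\tilde E$ of $H^*(M)$. It conjugates $(L(\eta),\Lambda(f))$ to $(L(\eta'),\Lambda(f))$, so it maps $H_j$ to $H'_j$. The element $\nu_{f,a}$ lowers the $\eta$-weight by one, as one checks on $H^2$. So $\tilde E$ induces the identity on $\operatorname{gr}^F$.

Hence $\beta$ acts as $\tilde E$, and is multiplicative. Finally, $\tilde E[\sigma]$ and $[\sigma]+tf$ both lie in $[\sigma]+\mathbb Cf$ and are orthogonal to $\eta'$. They are therefore equal. ∎

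We recall a classical fact about orthogonal groups, going back to Eichler.

**Lemma 8.2.** *Let $f,\eta$ be isotropic with $q(f,\eta)=1$, and put $\Pi=\langle f,\eta\rangle$. Every element of $O(H^2(M))$ has the form $E_1\cdots E_s\,u$, where $E_i\in N_f\cup N_\eta$ and $u$ is the identity on $\Pi^\perp$.*

*Proof.* The group $O(\Pi)$ normalizes the group generated by $N_f$ and $N_\eta$. So these products form a subgroup $G$.

For a non-isotropic $a\in\Pi^\perp$, direct calculation shows that $E_{f,a}E_{\eta,\,2a/q(a,a)}E_{f,a}$ sends $a$ to $-a$ and fixes $\langle f,\eta,a\rangle^\perp$. So $G$ contains the reflection in $a$. It therefore contains $O(\Pi^\perp)$. By the transitivity of $N_f$, it contains the stabilizer of the line $\mathbb Qf$.

It remains to show that $G$ is transitive on isotropic lines. A line not orthogonal to $f$ is moved to $\mathbb Q\eta$ by $N_f$. A line not orthogonal to $\eta$ is moved to $\mathbb Qf$ by $N_\eta$. These two lines are exchanged by $O(\Pi)$. Finally, a suitable element of $N_f$ moves a line in $\Pi^\perp$ to one not orthogonal to $\eta$. ∎

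**Proof of Theorem B.** We may assume $X,X'\in\mathcal T$, so that $\varphi\in O(H^2(M))$. Choose $f,\eta\in NS(X)_{\mathbb Q}$ as in Lemma 8.2, and write $\varphi=E_1\cdots E_su$. Put $\gamma_i=E_1\cdots E_i$ and $\sigma_i=\gamma_i[\sigma]$. Since $u$ fixes $[\sigma]$, we have $\sigma_0=[\sigma]$ and $\sigma_s=\varphi[\sigma]$.

If $h$ is ample on $X$, then $\gamma_ih$ is a positive rational class orthogonal to $\sigma_i$. So every member of $\mathcal T$ with period $\sigma_i$ is projective. Moreover,
$$\sigma_i=\sigma_{i-1}+t_if_i,\qquad t_i\in\mathbb C,$$
where $f_i$ is $\gamma_{i-1}f$ or $\gamma_{i-1}\eta$. This is a rational isotropic class orthogonal to $\sigma_{i-1}$.

Start from a member of $\mathcal T$ with period $\sigma_{i-1}$. By (F3) and (F2), we can pass to one with the same period on which $f_i$ defines a Lagrangian fibration. By (F4) and Proposition 8.1, we can then pass to one with period $\sigma_i$. Together these steps give an isomorphism of Chow motives that is multiplicative on cohomology and sends $\sigma_{i-1}$ to $\sigma_i$.

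Compose these isomorphisms and apply (F2) once more. We obtain the required isomorphism $\beta:\mathfrak h(X)\to\mathfrak h(X')$.

The transcendental part of $H^2(X)$ is a simple Hodge structure, so $\beta$ and $\varphi$ agree on it. Their difference on $H^2$ therefore factors through a linear map $NS(X)_{\mathbb Q}\to NS(X')_{\mathbb Q}$. Such a map is induced by a sum of products of curves and divisors. Hence $\varphi$ is algebraic. ∎

**Proof of Corollary D.** Let $X$ be isotropic. Then $NS(X)_{\mathbb Q}$ contains a hyperbolic plane, which represents every rational number. Let $\delta\in H^2(M)$ be any class of negative square. By Witt's theorem, some rational isometry sends a vector of this plane to $\delta$. It moves the period of $X$ into $\delta^\perp$, and the new period is orthogonal to a positive rational class in $\delta^\perp$.

For (1), take for $\delta$ the exceptional class of a Hilbert scheme. By surjectivity of the period map for K3 surfaces, $H^2(X)$ is Hodge isometric to $H^2(S^{[n]})$ for a projective K3 surface $S$. Apply Theorem B.

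For (2), the hypothesis makes $S^{[n]}$ isotropic. The spaces $H^2(M_H(v))$ and $H^2(S^{[n]})$ are the orthogonal complements of two algebraic vectors of square $2n-2$ in the rational Mukai lattice. Witt's theorem, applied to the algebraic part, shows that they are Hodge isometric. Apply Theorem B.

For (3), take for $\delta$ the exceptional class of O'Grady's resolution. By surjectivity of the period map for locally trivial deformations [BL], $H^2(X)$ is Hodge isometric to $H^2(\tilde Y)$. Here $\tilde Y$ is the crepant resolution of a projective locally trivial deformation of O'Grady's singular sixfold. Floccari and Fu [FF] prove the Hodge conjecture for all powers of every such $\tilde Y$. By Theorem B, $\mathfrak h(X)\cong\mathfrak h(\tilde Y)$. ∎

**Remark 8.3.** Suppose that $X$ has a Lagrangian fibration, with class $f$. Then Theorem A for $X$ does not need [SYZ].

The monodromy group is arithmetic [Ve2]. By Borel density, some monodromy translate $f'$ of $f$ satisfies $q(f,f')\ne0$. For $f$ and $f'$, statement (F3) follows from [SV2] alone. Choose $E\in N_f$ such that $E\eta$ is proportional to $f'$. The deformation $X_t$ with period $E[\sigma]$ is projective, and both $f$ and $f'$ are divisor classes on it.

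As in Section 7, $\Lambda(f)$ and $\Lambda(f')$ are algebraic on $X_t$. Since $f+f'$ is not isotropic, the powers of $\Lambda(f+f')$ give algebraic isomorphisms $H^{4n-i}(X_t)\to H^i(X_t)$ for $i\le2n$. Proposition 8.1 transports them to $X$. Their existence is equivalent to the Lefschetz standard conjecture [Kl].
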